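# Uniqueness of blow-ups for two-valued Dirichlet minimizers, the Signorini problem and optimal partitions in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-valued Dirichlet minimizer on a domain of $\mathbb R^3$ has a unique tangent map at every point, and that the possible frequencies form a discrete set. The same conclusions follow in $\mathbb R^3$ for the Signorini problem, the optimal partition problem, and $\mathbb Z/2$-harmonic spinors and 1-forms. The tool is an epiperimetric inequality modelled on the logarithmic one of Colombo, Spolaor and Velichkov. It needs no classification or nondegeneracy of the blow-ups.

## 1. Introduction

Let $\mathbb A=\mathbb R^k/\{\pm1\}$, with the quotient metric. A two-valued Dirichlet minimizer in Almgren's sense has the form $\{h+u,h-u\}$, where $h$ is harmonic and $u$ is an $\mathbb A$-valued minimizer [DS, Lemma 3.23]. Here a *minimizer* is a map $u\in W^{1,2}_{\rm loc}(\Omega;\mathbb A)$ that minimizes $\int|\nabla u|^2$, for its own boundary values, on every ball compactly contained in $\Omega$. Throughout, $\Omega\subset\mathbb R^3$ is open and connected.

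We also consider two free boundary problems.

* **The Signorini (thin obstacle) problem.** The function $u\in C(B_1)$ is even in $x_3$, superharmonic, nonnegative on $\{x_3=0\}$, and harmonic outside the contact set $\{x_3=0,\ u=0\}$.
* **The optimal partition problem.** The map $u=(u_1,\dots,u_\nu)$ minimizes $\int|\nabla u|^2$, for its own boundary values, subject to $u_i\ge0$ and $u_iu_j=0$ for $i\ne j$.

In each problem, Almgren's monotonicity formula gives homogeneous blow-ups along subsequences. The question is whether they depend on the subsequence.

### Previous results

*Dirichlet minimizers.* Tangent maps are unique on two-dimensional domains [DS]. In dimension $m\geq 3$, Krummel and Wickramasekera [KW] proved uniqueness at $\mathcal H^{m-2}$-almost every singular point and, for two-valued maps, at points of frequency $1/2$. Li, Parise and Zhang [LPZ] treat frequency $1/2$ for Taubes's $\mathbb Z/2$-harmonic spinors [T]. These results concern cylindrical blow-ups. Non-cylindrical ones exist in $\mathbb R^3$ [TW].

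*Signorini problem.* Uniqueness is known in the following cases:

* frequency $3/2$ [ACS];
* even frequencies [GP, CSV2] and odd frequencies [FRS, SY1, CV];
* almost every free boundary point [CSV3];
* half-space profiles of frequency $7/2$ in $\mathbb R^3$ [SY2].

Integer frequencies are isolated [CSV2, SY3]. Franceschini and Savin [FS] excluded the intervals $(2j,2j+1)$. They also constructed solutions in $\mathbb R^3$ with frequencies that do not occur in the plane.

*Optimal partitions.* Uniqueness at singular points was proved for triple junctions by Ognibene and Velichkov [OV], and for tetrahedral junctions by De Silva, Savin and Shahgholian [DSS].

To my knowledge, uniqueness at every point and discreteness of the frequencies were open in dimension three for all these problems.

### New results

**Theorem 1.** Let $k\ge1$.

1. Let $u\not\equiv0$ be a minimizer in $\Omega\subset\mathbb R^3$ and let $x_0\in\Omega$. There are $\kappa\ge0$ and a nonzero $\kappa$-homogeneous minimizer $u_0$ such that
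$$r^{-\kappa}u(x_0+r\,\cdot)\longrightarrow u_0\quad\text{locally uniformly as } r\downarrow0. \tag{1}$$
2. Only finitely many numbers in any bounded interval are degrees of nonzero homogeneous minimizers $\mathbb R^3\to\mathbb A$.

Combining (1) with the Taylor expansion of $h$ shows that every two-valued Dirichlet minimizer in dimension three has unique tangent maps.

**Theorem 2.** Let $u\not\equiv0$ solve the Signorini problem or the optimal partition problem in dimension three. At every contact point, respectively every zero of $u$, (1) holds with a nonzero homogeneous solution $u_0$. For both problems the set of possible frequencies is locally finite, even when all values of $\nu$ are allowed.

Theorem 1 also applies to $\mathbb Z/2$-harmonic spinors and 1-forms on domains of $\mathbb R^3$, by Lemma 8. We do not obtain an explicit rate in (1), and we do not treat curved metrics or more than two sheets.

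### The epiperimetric inequality

Fix $\kappa\ge0$ and put $\lambda=\kappa(\kappa+1)$ and $a=2\kappa+1$. Define
$$W(w)=\int_{B_1}|\nabla w|^2-\kappa\int_{S^2}|w|^2,\qquad F(c)=\int_{S^2}|\nabla c|^2-\lambda|c|^2 .$$
The $\kappa$-homogeneous extension $z_c$ of a trace $c$ has $W(z_c)=F(c)/a$. The best possible gain over $z_c$ is measured by
$$G(c)=F(c)-a\inf\{W(w):w\in W^{1,2}(B_1;\mathbb A),\ w|_{S^2}=c\}\ \ge0 .$$

Call a nondecreasing function $\sigma:[0,\infty)\to[0,\infty)$ *admissible* if $\int_0^1\sigma(s)s^{-2}ds<\infty$. This implies $\sigma(s)=o(s)$ as $s\to0$.

For $p\in(2,\infty)$, let $\mathcal T(n,p,M)$ be the set of $c:S^2\to\mathbb A$ with $\|c\|_{W^{1,p}}\le M$ and at most $n$ zeros.

**Theorem 3.** For all $k,\kappa,n,p,M$ there is an admissible $\sigma$ such that
$$|F(c)|\le\sigma\big(\sqrt{G(c)}\big)\qquad\text{for all }c\in\mathcal T(n,p,M).$$

For $\sigma(s)=Cs^{2/(1+\gamma)}$ this reads $\inf W\le W(z_c)-\varepsilon|W(z_c)|^{1+\gamma}$. That is the form of the logarithmic epiperimetric inequality of [CSV1], and admissibility is their condition $\gamma<1$.

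We follow the key idea of [CSV1]. Explicit competitors control all but finitely many degrees of freedom. The remaining ones range over a space with a degenerate boundary, and are controlled by a weaker nonlinear inequality that is still summable over scales. In [CSV1] that space is the cone of nonnegative matrices. Here it is the space of branch points on $S^2$, which may collide at many different scales. Collisions produce logarithms, so the reduced energy need not be analytic. We prove instead that it is definable in an o-minimal structure.

The finite-dimensional reduction goes back to Simon [Si], and was used for epiperimetric inequalities in [ESV]. Step 4 of Section 4 adapts Kurdyka's proof of his gradient inequality [K].

## 2. Preliminaries

The map $\iota(\pm y)=y\otimes y/|y|$ embeds $\mathbb A$ bi-Lipschitzly in $\mathbb R^{k\times k}$. A map $w$ is Sobolev exactly when $\iota\circ w$ is. Expressions that are even in $(w,\nabla w)$ are well defined almost everywhere. Unlabelled norms are $L^2(S^2)$ norms.

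### Quoted results

Let $u\not\equiv0$ be a minimizer with zero set $Z$. Put $D(r)=\int_{B_r}|\nabla u|^2$, $H(r)=\int_{\partial B_r}|u|^2$ and $N(r)=rD(r)/H(r)$.

**(A)** (Almgren; see [DS, Chapter 3].) For some $\alpha\in(0,1)$ we have $[u]_{C^\alpha(B_{1/2})}\le C D(1)^{1/2}$. Off $Z$, $u$ is locally $\pm$ a harmonic function. Moreover $H>0$, $N$ is nondecreasing, and for almost every $r$
$$D=\int_{\partial B_r}u\cdot\partial_ru,\qquad H'=\frac{2H}r+2D,\qquad D'=\frac Dr+2\int_{\partial B_r}|\partial_ru|^2 .$$
If $u(0)=0$, the maps $u(r\cdot)/\|u(r\cdot)\|$ subconverge locally uniformly, along any sequence $r\to0$, to nonzero minimizers homogeneous of degree $N(0+)>0$.

**(B)** ([DMSV, Theorem 2.5].) If $u$ is a nonconstant minimizer on $B_{64}$ with $N\le\Lambda$, then
$$|\{x\in B_{1/8}:\operatorname{dist}(x,Z)<\rho\}|\le C(k,\Lambda)\rho^2\quad\text{for all }\rho>0 .$$
The smoothed frequency used in [DMSV] is a weighted average of $N$, so it is also at most $\Lambda$.

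**(C)** ([DM1, DM2].) The structure $\mathbb R_{\rm an,exp}$ is o-minimal, and *definable* always refers to it. Semialgebraic functions, $\log$, real powers, and restrictions to compact boxes of functions analytic near the box are definable. First-order constructions, such as suprema and derivatives, preserve definability. We use two properties:

* A definable family of nonempty sets has a definable selection.
* A definable function on $(0,1)$ is $C^1$ and monotone on some $(0,s_0)$. In particular, a bounded definable curve has finite length near $0$.

### Identities

For $w\in W^{1,2}(B_1;\mathbb A)$ put $v(t)=e^{\kappa t}w(e^{-t}\cdot)|_{S^2}$. Polar coordinates and one integration by parts, justified by Hardy's inequality, give
$$W(w)=\int_0^\infty e^{-at}\big(F(v)+\|\partial_tv\|^2\big)\,dt. \tag{2}$$

Now let $w=u\not\equiv0$ be a minimizer, and set
$$E(t)=N(e^{-t})-\kappa,\qquad q(t)=\frac{\|\partial_tv\|}{\|v\|},\qquad c(t)=\frac{v}{\|v\|}.$$
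The identities in (A) give, for almost every $t$,
$$(\log\|v\|)'=-E,\qquad E'=-2q^2+2E^2,\qquad F(c)=aE+q^2,\qquad G(c)=q^2. \tag{3}$$
The last identity follows from the third. Indeed, the normalized rescaling of $u$ attains the infimum in $G(c)$, and its energy $W$ equals $E$. These identities hold for any $\kappa\geq0$.

### Good spheres

**Lemma 4.** Given $k$ and $\Lambda$, there are $n$, $p>2$ and $M$ with the following property. If $u\not\equiv0$ is a minimizer on $B_{1024}$ with $u(0)=0$ and $N\le\Lambda$, then $c(t)\in\mathcal T(n,p,M)$ for a set of $t\in[0,1]$ of measure at least $1/2$.

*Proof.* Normalize $H(1)=1$. The frequency bound gives $D(4)\le C$, and $H\ge1/C$ on $[1/e,1]$. By the Hölder estimate and interior estimates for harmonic functions,
$$|u|\le C,\qquad|\nabla u|\le C\operatorname{dist}(\cdot,Z)^{\alpha-1}\quad\text{in }B_1\setminus Z.$$
By (B), rescaled, the $\rho$-neighbourhood of $Z$ has volume at most $C\rho^2$ in $B_2$. Hence $\int_{B_1}|\nabla u|^p\le C$ for any fixed $p\in(2,2/(1-\alpha))$.

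The volume bound also gives $\mathcal H^1(Z\cap \overline B_1)\le C$. By Eilenberg's inequality, $\int_0^1\#(Z\cap\partial B_r)\,dr\le C$. Chebyshev's inequality concludes the proof. ∎

## 3. The competitor

Put $\beta=1-2/p$ and $m=2/\beta$, so that $\frac1m+\frac1p=\frac12$.

For even $n\geq0$, let $\mathrm{Conf}_n$ be the set of $n$-tuples $\omega$ of distinct points of $S^2$. Let $L_\omega$ be the flat Euclidean line bundle on $S^2\setminus\omega$ with holonomy $-1$ around each $\omega_i$. Let $H_\omega$ be the Hilbert space of its sections $f$ with $f,\nabla f\in L^2$.

Each $f\in H_\omega^k$ defines a map $\pm f\in W^{1,2}(S^2;\mathbb A)$. We write $Q(f)=F(\pm f)$, which is a quadratic form on $H_\omega^k$. Its inner variation along a smooth vector field $X$ is
$$\delta Q(f)[X]=\int_{S^2}(|\nabla f|^2-\lambda|f|^2)\operatorname{div}X-2\sum_{i,j}\nabla_if\cdot\nabla_jf\;\nabla_iX^j .$$

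Let $0<s\le1$. Call $(\omega,f)$, with $f\in H^k_\omega$, an *$(s,K)$-critical pair* if:

* **(a)** $\|f\|_{W^{1,p}}\le K$, and $\operatorname{dist}(\omega_i,\omega_j)^\beta\ge s$ for $i\neq j$;
* **(b)** $|Q(f,g)|\le Ks\|g\|_{H^1}$ for all $g\in H_\omega^k$;
* **(c)** $|\delta Q(f)[X]|\le K\big(s\|X\|_{W^{1,m}}+s^2\|X\|_{C^1}\big)$ for all smooth $X$.

**Proposition 5.** Let $c\in\mathcal T(n,p,M)$ and $G(c)\le s^2$, with $0<s\le1$. There is an $(s,K)$-critical pair $(\omega,f)$ with at most $n$ points such that $|F(c)-Q(f)|\le Ks^2$. The constant $K$ depends only on $k,\kappa,n,p,M$.

*Proof.* **Step 1: separating the branch points.** Let $Z_c$ be the zero set of $c$ and put $\delta=s^{1/\beta}$. Choose $0\le\eta\le1$ with $|\nabla\eta|\le1/\delta$, equal to $0$ where $\operatorname{dist}(\cdot,Z_c)\le2\delta$ and to $1$ where $\operatorname{dist}(\cdot,Z_c)\ge3\delta$. Set $c^t=(1-t+t\eta)c$ for $t\in[0,1]$.

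Morrey's inequality gives $|c|\le C\delta^\beta$ on the $3\delta$-neighbourhood of $Z_c$, which has area at most $C\delta^2$. Hence $\|c^t\|_{W^{1,p}}\le C$. By Hölder's inequality, the squared $H^1$ norm of $c^t$ on this neighbourhood is at most $C\delta^{2\beta}=Cs^2$. Therefore
$$|F(c^t)-F(c)|+\|\partial_tc^t\|^2\le Cs^2. \tag{4}$$

On $S^2\setminus Z_c$ the two values of $c$ define a double cover. So $c$ is given there by a section of $L\otimes\mathbb R^k$, for a flat line bundle $L$. Let $Z'\subset Z_c$ be the set of points around which $L$ has holonomy $-1$. It has even cardinality.

Let $V$ be the closed $\delta$-neighbourhood of $Z_c$. Form $\omega$ by choosing one point of $Z'$ in each component of $V$ that contains an odd number of them. The chosen points are even in number and at mutual distance at least $\delta$.

The points of $Z'\setminus\omega$ can be joined in pairs by paths in $V$. Hence $L$ and $L_\omega$ have the same holonomy along every loop in $S^2\setminus V$, and are isomorphic there. Since $\eta$ vanishes near $V$, we get $c^1=\pm f$ with $f\in H^k_\omega$. This proves (a) and the bound on $F(c)-Q(f)$.

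**Step 2: comparison.** Suppose $f_\tau$, $|\tau|\le\tau_0$, is a deformation of $f_0=\pm f$ such that
$$F(f_\tau)\le Q(f)+\tau T+C\tau^2R^2,\qquad\|\partial_\tau f_\tau\|\le CR. \tag{5}$$
Define a competitor $w$ with trace $c$ by
$$v(t)=c^t\ \text{ on }[0,1],\qquad v(t)=f_{(t-1)\tau}\ \text{ on }[1,2],\qquad v(t)=f_\tau\ \text{ on }[2,\infty).$$
By (2), (4) and (5),
$$-s^2\le aW(w)-F(c)\le Cs^2+\theta\tau T+C\tau^2R^2,$$
where $\theta=a\int_1^\infty e^{-at}\min(t-1,1)\,dt>0$. Take $\tau$ with sign opposite to $T$ and $|\tau|=\min(s/R,\tau_0)$. This gives
$$|T|\le C(sR+s^2/\tau_0). \tag{6}$$

For (b), use $f_\tau=\pm(f+\tau g)$, with $T=2Q(f,g)$, $R=\|g\|_{H^1}$ and $\tau_0=\infty$.

For (c), a partition of unity lets us assume that $X$ is supported in a fixed compact part of a stereographic chart, with area density $\varrho$. Take $f_\tau=\pm f\circ(\mathrm{id}+\tau X)^{-1}$ and $\tau_0=1/(C\|X\|_{C^1})$. Then
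$$F(f_\tau)=\int\Big(|\nabla f\,(1+\tau DX)^{-1}|^2-\lambda\varrho(z+\tau X)|f|^2\Big)\det(1+\tau DX)\,dz .$$
The linear term in $\tau$ is $\tau\,\delta Q(f)[X]$. By Hölder's inequality, the remainder is at most
$$C\tau^2\int(|X|+|DX|)^2(|f|^2+|\nabla f|^2)\le C\tau^2\|X\|_{W^{1,m}}^2 .$$
Similarly $\|\partial_\tau f_\tau\|\le C\|X\|_{L^m}$. So (5) holds with $R=\|X\|_{W^{1,m}}$, and (6) is (c). ∎

## 4. A gradient inequality that is uniform under collisions

**Proposition 6.** Given $k,\kappa,p,K$ and an even $n$, there is an admissible $\sigma$ such that $|Q(f)|\le\sigma(s)$ for every $(s,K)$-critical pair with $\omega\in\mathrm{Conf}_n$.

Theorem 3 follows from Propositions 5 and 6. If $0<G(c)\le1$, take $s=\sqrt{G(c)}$. If $G(c)=0$, let $s\to0$. If $G(c)>1$, use that $F$ is bounded on $\mathcal T(n,p,M)$.

*Proof of Proposition 6.* Call $P\subset\mathrm{Conf}_n$ *good* if the conclusion holds, with some admissible $\sigma$, for the pairs with $\omega\in P$. Finite unions of good sets are good. If $\mathrm{Conf}_n$ were not good, the complements of good sets would therefore extend to an ultrafilter containing no good set.

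So it suffices to fix an ultrafilter $\mathcal U$ on $\mathrm{Conf}_n$ and find a good set in it. The ultrafilter serves only to give every bounded function of $\omega$ a limit. Let $\omega^0=\lim_{\mathcal U}\omega\in(S^2)^n$; its entries may coincide. Fix a stereographic coordinate $z$ in which all $\omega_i^0$ are finite.

**Step 1: reduction to finite dimensions.** Given $\varepsilon>0$, Vitali's theorem provides disjoint closed discs $O_1,\dots,O_d$ of radius at most $\varepsilon$ that avoid the points $\omega_i^0$ and cover $S^2$ up to area $\varepsilon^4$.

Let $U$ be a union of small open discs centred at the distinct points of $\omega^0$. We take their closures disjoint from each other, from the $O_j$ and from $\infty$. For $\omega$ near $\omega^0$, the restriction of $L_\omega$ to the connected set $S^2\setminus U$ is isomorphic to a fixed flat bundle, uniquely up to one overall sign. Trivialize the fixed bundle on each $O_j$, and define $\ell:H_\omega\to\mathbb R^d$ by
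$$\ell_j f=\Big(\frac{\lambda+1}{|O_j|}\Big)^{1/2}\int_{O_j}f .$$

Apply Poincaré's inequality on each $O_j$. On the rest of the sphere apply Hölder's inequality and the embedding $H^1(S^2)\subset L^4$ to $|f|$. This yields
$$(\lambda+1)\|f\|^2\le C\varepsilon^2\|f\|_{H^1}^2+|\ell f|^2,$$
with $C$ depending only on $\lambda$. Fix $\varepsilon$ so small that
$$B(f):=Q(f)+|\ell f|^2\ge\tfrac12\|f\|^2_{H^1}. \tag{7}$$

Define the symmetric $d\times d$ matrix $\Gamma(\omega)$ by
$$x\cdot\Gamma(\omega)x=\max_{f\in H_\omega}\big(2x\cdot\ell f-B(f)\big).$$
It does not depend on the overall sign. We prove the following in Section 5.

**Proposition 7.** $\Gamma$ is definable on some open definable set $P\in\mathcal U$.

We may shrink $P$ so that all $\omega_i$ lie in a fixed compact subset of $U$. For $\omega\in P$ and $x=(x^1,\dots,x^k)\in(\mathbb R^d)^k$ put
$$\Phi(\omega,x)=\min_{g\in H^k_\omega}\big(Q(g)+|\ell g-x|^2\big)=|x|^2-\sum_{i=1}^k x^i\cdot\Gamma(\omega)x^i .$$
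Then $\Phi$ is definable. Let $\varphi$ denote the minimizing $g$.

Nearby configurations are related by diffeomorphisms supported in $U$ and depending smoothly on $\omega$. Pulling back by them gives a smooth family of coercive quadratic problems on one Hilbert space. Hence $\Phi$ is smooth, and
$$\partial_x\Phi=2(x-\ell\varphi),\qquad\partial_\omega\Phi[\dot\omega]=\delta Q(\varphi)[X] \tag{8}$$
for every $X\in C_c^\infty(U)$ with $X(\omega_i)=\dot\omega_i$.

**Step 2: a choice of vector field.** In the coordinate $z$, put $\rho_{ij}=|\omega_i-\omega_j|$ and
$$|\dot\omega|_\omega=\sum_i|\dot\omega_i|+\sum_{i<j}\rho_{ij}^{\beta-1}|\dot\omega_i-\dot\omega_j| .$$
We use Shepard's interpolation weights $w_i=R_i^{-2}/\sum_jR_j^{-2}$, where $R_i=|z-\omega_i|$. They are smooth and sum to one, and $X_0=\sum_i w_i\dot\omega_i$ satisfies $X_0(\omega_i)=\dot\omega_i$. Differentiating,
$$DX_0=\sum_{i<j}w_iw_j\,(\dot\omega_i-\dot\omega_j)\otimes\nabla\log(R_j^2/R_i^2).$$
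We have $w_iw_j\le R_i^2R_j^2/(R_i^2+R_j^2)^2$ and $|\nabla\log(R_j^2/R_i^2)|=2\rho_{ij}/(R_iR_j)$. Therefore
$$|DX_0|\le\sum_{i<j}|\dot\omega_i-\dot\omega_j|\,\frac{\rho_{ij}}{R_i^2+R_j^2}.$$
The last fraction has supremum $2/\rho_{ij}$ and $L^m(\mathbb C)$ norm $C\rho_{ij}^{\beta-1}$.

Let $X=\chi X_0$, where $\chi\in C_c^\infty(U)$ is a fixed cutoff equal to $1$ at all possible positions of the $\omega_i$. Under the separation condition in (a) we obtain
$$\|X\|_{W^{1,m}}+s\|X\|_{C^1}\le C|\dot\omega|_\omega. \tag{9}$$

**Step 3: critical pairs give almost critical points of $\Phi$.** Let $(\omega,f)$ be $(s,K)$-critical with $\omega\in P$, and take $x=\ell f$. The equation for $\varphi$ is $B(\varphi,g)=x\cdot\ell g$. Hence $B(f-\varphi,g)=Q(f,g)$ for all $g$. By (b) and (7),
$$\|f-\varphi\|_{H^1}\le Cs,\qquad 0\le Q(f)-\Phi(\omega,x)=B(f-\varphi)\le Cs^2. \tag{10}$$
By Hölder's inequality with exponents $m,p,2$,
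$$|\delta Q(\varphi)[X]-\delta Q(f)[X]|\le Cs\|X\|_{W^{1,m}}+Cs^2\|X\|_{C^1}.$$
Combine this with (c), (8), (9) and (10). For a constant $C_1$ independent of $s$ and of the pair, we get
$$|x|\le C_1,\qquad|d\Phi(\omega,x)[\dot\omega,\dot x]|\le C_1s\,(|\dot\omega|_\omega+|\dot x|)\quad\text{for all }\dot\omega,\dot x. \tag{11}$$

**Step 4: the modulus.** Let $Y_s$ be the set of $(\omega,x)$ with $\omega\in P$ that satisfy (11). Let $\vartheta(s)=\sup_{Y_s}|\Phi|$, with $\sup\emptyset=0$. The family $Y_s$ is definable and increasing in $s$. Since $\Phi$ is quadratic in $x$, we have $2\Phi=x\cdot\partial_x\Phi$, and so $\vartheta(s)\le C_1^2s$.

We claim that $\vartheta$ is admissible. This is clear if it vanishes near $0$. Otherwise, choose a definable curve $\gamma(s)=(\omega(s),x(s))\in Y_s$ with $|\Phi(\gamma(s))|\ge\vartheta(s)/2$.

The curve $\gamma$ is bounded and definable. So are the curves $y_{ij}=\rho_{ij}^{\beta-1}(\omega_i-\omega_j)$. By (C), all of them are $C^1$ and have finite length on some $(0,s_0)$. Moreover $|y_{ij}'|\ge\beta\rho_{ij}^{\beta-1}|\omega_i'-\omega_j'|$. Hence $l(s)=|\omega'(s)|_{\omega(s)}+|x'(s)|$ is integrable on $(0,s_0)$.

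Since $\Phi(\gamma(s))\to0$ as $s\to0$, (11) gives $\vartheta(s)\le2C_1\int_0^st\,l(t)\,dt$. By Fubini's theorem,
$$\int_0^{s_0}\frac{\vartheta(s)}{s^2}\,ds\le2C_1\int_0^{s_0}l(t)\,dt<\infty .$$
This proves the claim. By Step 3, $|Q(f)|\le\vartheta(s)+Cs^2$, so $P$ is good. ∎

## 5. Proof of Proposition 7

All limits in this section are along $\mathcal U$. The case $n=0$ is trivial.

Call a Banach-space-valued function of $\omega$ *tame* if, on some open definable set in $\mathcal U$, it has the form $\mathcal A\circ g$, where:

* $g$ is a continuous definable map into a Euclidean space, with a finite limit $g^0$;
* $\mathcal A$ is real-analytic near $g^0$.

Bounded continuous definable functions are tame. A function of finitely many tame maps that is analytic near their limits is tame. This covers continuous multilinear operations, and inversion when the limit is invertible. Tame scalar functions are continuous and definable after restriction to a set $\{|g-g^0|<\epsilon\}$, which is open, definable and in $\mathcal U$. We make finitely many such restrictions without comment.

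We shall represent $B$ by a tame family of operators on a fixed Hilbert space.

### Step 1: necks

Consider an annulus $r_-<r<r_+$ in any stereographic coordinate $re^{i\theta}$. Sections of a flat line bundle on it are periodic or antiperiodic in $\theta$. We expand them in the $L^2$-normalized modes $\cos\mu\theta$ and $\sin\mu\theta$, where $\mu\ge0$ and $2\mu\in\mathbb Z$. A mode with coefficient $y(r)$ contributes to $Q$ the amount
$$\int_{r_-}^{r_+}\Big(r^2y'^2+\Big(\mu^2-\frac{4\lambda r^2}{(1+r^2)^2}\Big)y^2\Big)\frac{dr}r. \tag{12}$$
The Euler–Lagrange equation is Legendre's equation. It has the solution $r^\mu A_\mu(r^2)$, where
$$A_\mu(\xi)={}_2F_1\Big(-\kappa,\kappa+1;1+\mu;\frac{\xi}{1+\xi}\Big).$$
The hypergeometric coefficients are dominated in modulus by those for $\mu=0$. So there is $R>0$ such that all $A_\mu$ are holomorphic and satisfy $|A_\mu-1|\le\frac12$ on $|\xi|\le R^2$. In particular
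$$A_\mu(\xi)^{-2}=\sum_{j\ge0}c_{\mu j}\xi^j,\qquad c_{\mu0}=1,\qquad|c_{\mu j}|\le4R^{-2j}.$$

Assume $r_+\le R/2$ and put $\rho=r_-/r_+$. Substitute $y=r^\mu A_\mu(r^2)\tilde y$ in (12) and integrate by parts. The minimum of (12) with $y(r_\pm)=y_\pm$ is then found to be
$$b_\mu(r_+)y_+^2-b_\mu(r_-)y_-^2+J_\mu\Big(\frac{\rho^\mu y_+}{A_\mu(r_+^2)}-\frac{y_-}{A_\mu(r_-^2)}\Big)^2, \tag{13}$$
where
$$b_\mu(r)=\mu+\frac{2r^2A_\mu'(r^2)}{A_\mu(r^2)},\qquad\frac1{J_\mu}=r_-^{2\mu}\int_{r_-}^{r_+}\frac{dr}{r^{2\mu+1}A_\mu(r^2)^2}.$$
The *neck form* is the sum of (13) over all modes. It is the minimum of $Q$ on the annulus with given boundary values. We regard it as a form on the fixed space of pairs of $H^{1/2}$ boundary values, with squared norm $\sum(1+\mu)(y_+^2+y_-^2)$.

**Claim.** If $r_\pm>0$ are tame and $\rho\to0$, then the neck form is tame. Its limit is $\sum\mu(y_+^2+y_-^2)$ plus a form that is bounded on $L^2$.

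By Cauchy's estimates, a uniformly bounded family of holomorphic functions on a polydisc is an analytic map into $\ell^\infty$. Hence the sequences $A_\mu(r_\pm^2)^{-1}$, $b_\mu(r_\pm)-\mu$ and $\rho^\mu=(\sqrt\rho)^{2\mu}$, indexed by $\mu$, are tame in $\ell^\infty$.

For $\mu>0$, termwise integration gives
$$\frac\mu{J_\mu}=\sum_{j\ne\mu}\frac{\mu\,c_{\mu j}r_+^{2j}}{2(\mu-j)}\big(\rho^{2j}-\rho^{2\mu}\big)+\mu\,c_{\mu\mu}r_+^{2\mu}\rho^{2\mu-1}\cdot\rho\log\frac1\rho .$$
The last term is present only for integer $\mu$. Regard $r_+$, $\sqrt\rho$ and $\rho\log(1/\rho)$ as three independent complex variables. Since $|\mu/(\mu-j)|\le1+2j$, the right side is holomorphic and bounded, uniformly in $\mu$, on the polydisc of radii $(3R/4,1,1)$. It equals $1/2$ when the last two variables vanish. So $(J_\mu/\mu)_{\mu>0}$ is tame in $\ell^\infty$, with limit the constant sequence $2$.

Finally, $1/J_0$ is $\log(1/\rho)$ plus an analytic function of $(r_-,r_+)$. Thus $J_0$ is continuous, definable and tends to $0$, so it is tame. Inserting these facts in (13) proves the Claim.

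For a punctured disc ($r_-=0$) with holonomy $-1$, finite energy selects the solution $r^\mu A_\mu(r^2)$. The neck form is then $\sum b_\mu(r_+)y_+^2$, and the Claim holds with $y_-$ omitted.

### Step 2: the tree of clusters

For $b\in\mathbb C$, the map $T_b(z)=(z-b)/(1+\bar bz)$ is a rotation of the sphere. Let $C(b,r)$ be the cap $\{|T_b|<r\}$. For nonempty $I\subset\{1,\dots,n\}$ put
$$z_I=\omega_{\min I},\qquad r_I=\max_{i\in I}|T_{z_I}(\omega_i)| .$$
These are continuous definable functions of $\omega$.

We build a finite rooted tree. The root $o$ has $r_o=1$, and its children are the classes of indices with equal $\omega_i^0$. For a vertex $I$ with $|I|\ge2$, use the coordinate $\zeta_I=T_{z_I}/r_I$. The children of $I$ are the classes $J\subset I$ on which $\zeta_I(\omega_i)$ has the same limit, denoted $\zeta_J^0$.

Each such $I$ has at least two children, because one limit is $0$ and another has modulus $1$. So the construction ends with singletons, which are the leaves. If $J$ is a child of $I$, then $r_J/r_I\to0$.

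Fix a small $\epsilon>0$. On a set in $\mathcal U$, the sphere is divided along circles into the *pieces*
$$\Omega_o=S^2\setminus\bigcup_{J\text{ child of }o}C(z_J,\epsilon),\qquad\Omega_I=C(z_I,2r_I)\setminus\bigcup_{J\text{ child of }I}C(z_J,\epsilon r_I)\quad(|I|\ge2),$$
and the *necks*
$$\{2r_J<|T_{z_J}|<\epsilon r_I\},\qquad J\text{ a child of }I\ \ (\text{including } I=o).$$
The necks at the leaves are discs punctured at the $\omega_i$. Step 1 applies to every neck.

### Step 3: fixed models for the pieces

Let $J$ be a child of $I\ne o$, and put $b=(z_J-z_I)/r_I$. This is bounded, hence tame. A direct computation gives
$$M_J(\xi):=\zeta_I\big(T_{z_J}^{-1}(r_I\xi)\big)=\frac{b+(1+z_I\bar z_J)\xi}{1+\bar z_Iz_J-r_I^2\,\bar b\,\xi}.$$
So $M_J$ is tame with values in $C^1(\{|\xi|\le1\})$, and its limit is $\xi\mapsto\zeta_J^0+\xi$.

Choose fixed cutoffs $\chi_J$ equal to $1$ on $\{|\zeta-\zeta_J^0|\le\epsilon\}$ and supported in the disjoint concentric discs of radius $2\epsilon$. The map
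$$\Psi_I(\zeta)=\zeta+\sum_J\chi_J(\zeta)\big(M_J(\zeta-\zeta_J^0)-\zeta\big)$$
is tame in $C^1$ and tends to the identity. It is therefore a diffeomorphism from the fixed domain
$$\Omega_I^0=\{|\zeta|<2\}\setminus\bigcup_J\{|\zeta-\zeta_J^0|<\epsilon\}$$
onto $\zeta_I(\Omega_I)$. It carries the angle on each boundary circle to the angular coordinate of the adjacent neck.

For the root, put $\Omega_o^0=S^2\setminus\bigcup_J C(z_J^0,\epsilon)$, where $z_J^0=\lim z_J$, and
$$\Psi_o(z)=z+\sum_J\chi_J(z)\big(T_{z_J}^{-1}T_{z_J^0}(z)-z\big).$$
Here the $\chi_J$ have disjoint supports in $U$, and $\chi_J=1$ on $C(z_J^0,\epsilon)$. This map has the same properties and is the identity outside $U$.

The pullback of $L_\omega$ to $\Omega_I^0$ has holonomy $(-1)^{|J|}$ around the hole $J$. It is thus isomorphic to a fixed bundle $L_I$. Identify $L_I$ on each boundary circle, once and for all, with the standard periodic or antiperiodic bundle.

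The isomorphism of $L_\omega$ with the model on a piece or neck is unique up to sign. Start at the root with the identification used to define $\ell$, and descend the tree. Since a tree has no cycles, all signs can be chosen to match across all circles.

On $H^1(\Omega_I^0;L_I)$, the pullback of $Q|_{\Omega_I}$ is
$$\int_{\Omega_I^0}\Big(|\nabla f\,(D\Psi_I)^{-1}|^2-\frac{4\lambda r_I^2}{(1+r_I^2|\Psi_I|^2)^2}f^2\Big)\det D\Psi_I . \tag{14}$$
This form is tame. Its limit is the Dirichlet integral plus a form bounded on $L^2$. On the root piece, Sobolev norms are taken in the round metric.

### Step 4: conclusion

Let $\mathbf H=\bigoplus_IH^1(\Omega_I^0;L_I)$, the sum being over all pieces. This space does not depend on $\omega$, and $\ell$ is a fixed bounded map on it.

Minimize $B$ over all sections with prescribed restrictions to the pieces. The result is a form $\widetilde B_\omega$ on $\mathbf H$. It is the sum of the forms (14), the neck forms evaluated on traces, and $|\ell f|^2$. Hence it is tame.

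For each fixed $\omega$ it is coercive, by (7). Viewing it as an operator, we have
$$\Gamma(\omega)=\ell\,\widetilde B_\omega^{-1}\ell^* .$$

The maps $H^1\to L^2$, in the interior and on the boundary, are compact. By Steps 1 and 3, the limit $\widetilde B^0$ is therefore a coercive operator plus a compact one. So it is self-adjoint and Fredholm.

Let $\Pi$ be the orthogonal projection onto its finite-dimensional kernel, and put $S=\widetilde B_\omega+\Pi$. The limit of $S$ is invertible, so $S^{-1}$ is tame. We have
$$\widetilde B_\omega^{-1}=S^{-1}+S^{-1}\Pi\,(1-\Pi S^{-1}\Pi)^{-1}\,\Pi S^{-1},$$
where the middle inverse is taken on the range of $\Pi$. That inverse exists: if $y=\Pi S^{-1}y$, then $\widetilde B_\omega S^{-1}y=0$, so $y=0$.

Thus the entries of $\Gamma$ are rational functions of finitely many tame scalar functions. They are definable on an open definable set in $\mathcal U$. ∎

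This completes the proof of Theorem 3.

## 6. Proof of Theorem 1

**Part 1.** Take $x_0=0$. If $u(0)\ne0$, then (1) holds with $\kappa=0$. Otherwise let $\kappa=N(0+)$, so that $E(t)\downarrow0$. Put
$$q_j=\Big(\int_j^{j+1}q^2\,dt\Big)^{1/2}.$$
By the second identity in (3), $q_j\to0$.

For large $j$, Lemma 4 applies to $u(e^{-j}\cdot)$ with $\Lambda=\kappa+1$. The set where $q>2q_j$ has measure at most $1/4$ in $[j,j+1]$. So there is $t_j\in[j,j+1]$ at which (3) holds, $q(t_j)\le2q_j$, and $c(t_j)\in\mathcal T(n,p,M)$. Theorem 3 and (3) give
$$E(t_j)\le F(c(t_j))\le\sigma(2q_j).$$
Since $-E'\le2q^2$, it follows that
$$E(j)\le\tilde\sigma(q_j),\qquad\text{where }\tilde\sigma(s)=\sigma(2s)+2s^2 .$$

The function $\tilde\sigma$ is admissible, so $\tilde\sigma(s)=o(s)$. Hence there is $j_0$ such that $q_j\le1$ and $E(j)\le q_j/2$ for $j\ge j_0$. By (3) and the monotonicity of $E$,
$$E(j)-E(j+1)\ge2q_j^2-2E(j)^2\ge q_j^2 .$$
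Summing, we obtain
$$\sum_{i\ge j}q_i^2\le\tilde\sigma(q_j)\qquad\text{for }j\ge j_0. \tag{15}$$

For $l\ge0$ let $I_l=\{i\ge j_0:2^{-l-1}<q_i\le2^{-l}\}$. If $I_l$ is nonempty, apply (15) to its first element. This gives
$$\sum_{i\in I_l}q_i\le2^{l+1}\sum_{i\in I_l}q_i^2\le2^{l+1}\tilde\sigma(2^{-l}).$$
The right side is summable in $l$, by admissibility. Hence $\int^\infty q\,dt<\infty$.

Since $|(\log\|v\|)'|\le q$, the norm $\|v(t)\|$ has a finite positive limit. Therefore $\int^\infty\|\partial_tv\|\,dt<\infty$, and $v(t)$ converges in $L^2(S^2;\mathbb A)$.

By (A), the maps $r^{-\kappa}u(r\cdot)$ subconverge locally uniformly, along any sequence $r\to0$, to nonzero $\kappa$-homogeneous minimizers. All these limits have trace $\lim v(t)$, so they coincide. This proves (1).

**Part 2.** Suppose that positive degrees $\kappa_j\ne\kappa$ converge to some $\kappa\ge0$. By Lemma 4, the normalized traces $c_j$ of the corresponding homogeneous minimizers lie in a single class $\mathcal T(n,p,M)$.

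Use (3) with the parameter $\kappa$, and write $\epsilon_j=\kappa_j-\kappa$. Then $E=\epsilon_j$ and $q=|\epsilon_j|$. Theorem 3 gives
$$|a\epsilon_j+\epsilon_j^2|\le\sigma(|\epsilon_j|)=o(|\epsilon_j|),$$
which is impossible. ∎

## 7. Spinors, the Signorini problem and partitions

Let $\mathcal D=\sum_{i=1}^3\gamma_i\partial_i$, where the $\gamma_i$ are constant real matrices with $k$ columns and $\gamma_i^T\gamma_j+\gamma_j^T\gamma_i=2\delta_{ij}$. Examples are the Dirac operator and, for $k=3$, the operator $(\operatorname{div},\operatorname{curl})$.

The following principle is known; see [LPZ] and [St]. We include a short proof.

**Lemma 8.** Let $\psi:\Omega\to\mathbb A$ be continuous. Suppose that near each point where $\psi\neq0$ we have $\psi=\pm f$ with $\mathcal Df=0$. Then $\psi$ is a minimizer.

*Proof.* The local branches are harmonic, so $\Delta|\psi|^2=2|\nabla\psi|^2$ on $\{\psi\ne0\}$. Let $g$ be smooth and convex, vanish near $0$, and satisfy $0\le g'\le1$. Then
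$$\Delta g(|\psi|^2)\ge2g'(|\psi|^2)|\nabla\psi|^2\quad\text{in }\Omega.$$
Test this with a cutoff and let $g'\to1$ on $(0,\infty)$. We find that $|\nabla\psi|^2\mathbf 1_{\{\psi\ne0\}}$ is locally integrable.

The locally Lipschitz maps $(1-\epsilon/|\psi|)_+\psi$ converge uniformly to $\psi$. Their gradients are bounded by $|\nabla\psi|\mathbf 1_{\{\psi\ne0\}}$. Hence $\psi\in W^{1,2}_{\rm loc}$.

Now let $w\in W^{1,2}(B;\mathbb A)$ on a ball $B\Subset\Omega$. For $i\ne j$ the matrix $\gamma_i^T\gamma_j$ is antisymmetric. So $|\mathcal Dw|^2-|\nabla w|^2$ is a constant linear combination of $2\times2$ minors of $\nabla w$.

The components $\iota^{ij}=y^iy^j/|y|$ satisfy $\sum_l\iota^{il}d\iota^{jl}=y^idy^j$ away from $0$. Therefore
$$dy^i\wedge dy^j=\sum_ld\iota^{il}\wedge d\iota^{jl}.$$
Since gradients vanish almost everywhere on $\{w=0\}$, the minors of $\nabla w$ are almost everywhere sums of minors of the single-valued $W^{1,2}$ map $\iota\circ w$. Their integrals depend only on the trace of $w$. If $w=\psi$ on $\partial B$, we conclude that
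$$\int_B|\nabla w|^2-\int_B|\nabla\psi|^2=\int_B|\mathcal Dw|^2\ge0 .\qquad∎$$

*Proof of Theorem 2.* We use the following classical facts, from [AC, ACS] for the Signorini problem and from [GS, CL] for partitions.

* Solutions are locally Lipschitz. At the points in question, $\|\nabla u\|_{L^\infty(B_r)}\le Cr^{-1}\sup_{B_{2r}}|u|$.
* At those points, the $L^2$-normalized rescalings subconverge locally uniformly to nonzero homogeneous solutions.
* The zero set of a nonzero solution has empty interior.
* A Signorini solution is $C^1$ up to $\{x_3=0\}$ from each side.
* At a zero $x_0$ of an optimal partition, one of two things happens. Either only two components $u_i,u_j$ are present nearby, and $u_i-u_j$ is harmonic with nonzero gradient. Or the frequency exceeds $1$, and then $|u(x)|=o(|x-x_0|)$.

**Step 1: the gradient is a minimizer.** For a Signorini solution, put $\psi=\pm\nabla u$. At a point of the plane with $u>0$ we have $\partial_3u=0$. At a point of the plane with $u=0$ the tangential gradient vanishes. In both cases the two one-sided gradients agree up to sign, so $\psi$ is continuous.

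Suppose $\psi\ne0$ at a point of the plane. If $u>0$ there, then $u$ is harmonic nearby. Otherwise $\partial_3u\ne0$ nearby, so $u$ vanishes on the plane nearby and its odd reflection is harmonic. Either way, $\psi$ is locally $\pm$ the gradient of a harmonic function.

For a partition, put $\psi=\pm\nabla u_i$ on $\{u_i>0\}$. Put $\psi=\pm\nabla(u_i-u_j)$ near zeros of the first kind, and $\psi=0$ at zeros of the second kind. The gradient estimate shows that $\psi$ is continuous at the latter points too.

In both problems Lemma 8 applies with $\mathcal D=(\operatorname{div},\operatorname{curl})$. So $\psi$ is a minimizer with $k=3$. If $u$ is homogeneous of degree $\kappa>0$, then $\psi$ is homogeneous of degree $\kappa-1$. Part 2 of Theorem 1 therefore gives the local finiteness of the frequencies.

**Step 2: recovering $u$.** Let the given point be $0$. Since $u(0)=0$ and $u\not\equiv0$, we have $\psi\not\equiv0$. By Theorem 1 there is $\kappa\ge1$ such that $r^{1-\kappa}\psi(r\cdot)\to\psi_0\not\equiv0$ locally uniformly.

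The maps $u^r=r^{-\kappa}u(r\cdot)$ vanish at $0$ and are locally uniformly Lipschitz. By the gradient estimate, $\sup_{B_2}|u^r|$ is bounded away from zero. So every subsequential limit $u_0$ is nonzero. It is then a multiple of a normalized blow-up, and hence a homogeneous solution.

On the open dense set $\{u_0\ne0,\ x_3\neq0\}$ the convergence is locally a convergence of harmonic functions. Thus $\pm\nabla|u_0|=\psi_0$ there. It follows that $u_0$ has degree $\kappa$. Euler's identity and continuity then give
$$\kappa|u_0(x)|=|x\cdot\psi_0(x)|\qquad\text{for all }x .$$

So $|u_0(x)|$ does not depend on the subsequence. This leaves at most two possible values of $u_0(x)$ in the Signorini problem, and at most $\nu$ for partitions. The set of limit points of the bounded continuous curve $r\mapsto u^r(x)$ as $r\to0$ is connected, so it is a single point. Hence $u^r$ converges pointwise, and therefore locally uniformly. ∎

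## References

[AC] I. Athanasopoulos, L. Caffarelli, *Optimal regularity of lower dimensional obstacle problems*, Zap. Nauchn. Sem. POMI 310 (2004).

[ACS] I. Athanasopoulos, L. Caffarelli, S. Salsa, *The structure of the free boundary for lower dimensional obstacle problems*, Amer. J. Math. 130 (2008).

[CL] L. Caffarelli, F.-H. Lin, *Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries*, J. Amer. Math. Soc. 21 (2008).

[CSV1] M. Colombo, L. Spolaor, B. Velichkov, *A logarithmic epiperimetric inequality for the obstacle problem*, Geom. Funct. Anal. 28 (2018).

[CSV2] M. Colombo, L. Spolaor, B. Velichkov, *Direct epiperimetric inequalities for the thin obstacle problem and applications*, Comm. Pure Appl. Math. 73 (2020).

[CSV3] M. Colombo, L. Spolaor, B. Velichkov, *Almost everywhere uniqueness of blow-up limits for the lower dimensional obstacle problem*, Interfaces Free Bound. 23 (2021).

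[CV] M. Carducci, B. Velichkov, *An epiperimetric inequality for odd frequencies in the thin obstacle problem*, arXiv:2409.12110.

[DM1] L. van den Dries, C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. 85 (1994).

[DM2] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[DMSV] C. De Lellis, A. Marchese, E. Spadaro, D. Valtorta, *Rectifiability and upper Minkowski bounds for singularities of harmonic Q-valued maps*, Comment. Math. Helv. 93 (2018); arXiv:1612.01813.

[DS] C. De Lellis, E. Spadaro, *Q-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011).

[DSS] D. De Silva, O. Savin, H. Shahgholian, *Regularity of T-junctions in the optimal partition problem*, arXiv:2612.13914.

[ESV] M. Engelstein, L. Spolaor, B. Velichkov, *(Log-)epiperimetric inequality and regularity over smooth cones for almost area-minimizing currents*, Geom. Topol. 23 (2019).

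[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[FS] F. Franceschini, O. Savin, *Solutions to the thin obstacle problem with non-2D frequency*, arXiv:2504.16486.

[GP] N. Garofalo, A. Petrosyan, *Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem*, Invent. Math. 177 (2009).

[GS] M. Gromov, R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[K] K. Kurdyka, *On gradients of functions definable in o-minimal structures*, Ann. Inst. Fourier 48 (1998).

[KW] B. Krummel, N. Wickramasekera, *Fine properties of branch point singularities: two-valued harmonic functions* (preprint, 2013), and *Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions* (preprint, 2017).

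[LPZ] Y. Li, D. Parise, Y. Zhang, *On the regularity of branching loci for $\mathbb Z_2$-harmonic spinors*, arXiv:2611.21174.

[OV] R. Ognibene, B. Velichkov, *Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems*, arXiv:2412.00781.

[Si] L. Simon, *Asymptotics for a class of non-linear evolution equations, with applications to geometric problems*, Ann. of Math. 118 (1983).

[St] S. Stanbury, *Regularity of Q-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces*, arXiv:2611.14409.

[SY1] O. Savin, H. Yu, *Contact points with integer frequencies in the thin obstacle problem*, arXiv:2103.04013.

[SY2] O. Savin, H. Yu, *Half-space solutions with 7/2 frequency in the thin obstacle problem*, arXiv:2109.06399.

[SY3] O. Savin, H. Yu, *On the fine regularity of the singular set in the nonlinear obstacle problem*, arXiv:2101.11759.

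[T] C. H. Taubes, *The zero loci of Z/2 harmonic spinors in dimension 2, 3 and 4*, arXiv:1407.6206.

[TW] C. H. Taubes, Y. Wu, *Examples of singularity models for Z/2 harmonic 1-forms and spinors in dimension 3*, arXiv:2001.00227.
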